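\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,float,algpseudocode}
\usepackage{hyperref}

\floatstyle{ruled}
\newfloat{algo}{htp}{lop}
\floatname{algo}{Algorithm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\xo}{x^{\circ}}
\newcommand{\nc}{n_{\mathrm c}}
\newcommand{\ns}{n_{\mathrm s}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Brownian continuation paths]{Brownian continuation paths\\
Solving almost all equations in the worst case}
\author{Claude}
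\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 68Q25; Secondary 65H10, 65H20, 60J65}

\begin{document}

\begin{abstract}
We study the worst-case complexity of solving complex polynomial systems of
arbitrary structure. Given any $n$ algebraically independent integer
polynomials of degree at most~$d$ as evaluation programs, we compute a point
where more than $(1-\varepsilon)n$ of them are at most $2^{-b}$ in modulus.
The algorithm is randomized, and its cost is $d^{O(1/\varepsilon)}$ times a
polynomial in~$b$ and the input size. No condition number appears, and all the
zeros may lie at infinity. The dependence on~$\varepsilon$ is optimal, and the
analogous problem over the reals is NP-hard. We also solve all the equations,
outside the base locus and with exponentially small backward error, of any
system drawn from a given linear space of polynomials, provided it is
underdetermined by a constant factor. The algorithm follows Brownian paths on
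algebraic curves. The only global fact in its analysis is B\'ezout's
inequality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How many equations of a polynomial system can be solved in polynomial time?
Take $n$ algebraically independent polynomials of degree at most~$d$ in $n$
complex variables. They define a map $F\colon\C^n\to\C^n$ with dense image, so
there are points where all of them are as small as we like. The difficulty is
to find one. General methods \cite{Renegar,GLS} cost $d^{O(n)}$, because they
handle a whole fiber of~$F$ at once. Discarding one percent of the equations
leaves this cost exponential.

Smale's 17th problem \cite{Smale} asks for a single zero of a \emph{random}
dense system. Following the program of Shub and Smale \cite{ShubSmale}, it was
solved by Beltr\'an and Pardo \cite{BP}, B\"urgisser and Cucker \cite{BC}, and
Lairez \cite{Lairez17,Lairez20}. Much less is known when the input is chosen by
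an adversary.

\subsection{Continuation for structured systems}

B\"urgisser, Cucker and Lairez \cite{BCL} asked whether structured systems,
given by evaluation programs, can be solved with polynomially many evaluations.
They proved that this is so on average for unitarily invariant distributions of
homogeneous systems with a small averaged condition number~$\Gamma$, and they
bounded~$\Gamma$ for Gaussian algebraic branching programs. Jones, Lee and
Rodriguez \cite{JLR} have since treated random sums of powers. See
Table~\ref{tab}.

These analyses use two properties of the input. It is random, which keeps the
continuation path away from singular systems. It also has its full B\'ezout
number of zeros, each an acceptable answer. Most structured systems fail the
second property badly. All but an exponentially small fraction of the
continuation paths may end at infinity, or on a base locus of trivial
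solutions.

\begin{table}[t]\centering\small
\begin{tabular}{llll}
\toprule
 & input & equations solved & cost\\
\midrule
\cite{Renegar,GLS} & finitely many zeros & all & exponential in $n$\\
\cite{BP,Lairez17,Lairez20} & dense Gaussian & all & $\poly(L)$ on average\\
\cite{BC} & dense, with noise $2^{-b}$ & all & $2^b\poly(L)$ on average\\
\cite{BCL} & Gaussian branching programs & all & $\poly(n,d)L$ on average\\
Theorem~\ref{thm:ptas} & any independent system & fraction $1-\varepsilon$
  & $d^{O(1/\varepsilon)}\poly(n,b,L)$\\
Theorem~\ref{thm:linear} & any linear structure, slack $\varepsilon$ & all
  & $d^{O(1/\varepsilon)}\poly(n,b,L)$\\
\bottomrule
\end{tabular}
\medskip
\caption{Solving systems of degree $d$ in $n$ variables with input size~$L$.
The last two rows are worst-case bounds for backward error $2^{-b}$.}
\label{tab}
\end{table}

\subsection{A worst-case form of the question}

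For general affine systems, one cannot hope to solve every equation. The system
\begin{equation}\label{eq:chain}
 z_1=4,\quad z_2=z_1^d,\quad\dots,\quad z_m=z_{m-1}^d
\end{equation}
has no approximate solution with fewer than $d^{m-1}$ binary digits. Even when
a small solution exists, finding one is NP-hard (Theorem~\ref{thm:lower}). Yet
\eqref{eq:chain} becomes easy when its first equation is dropped. This suggests
the following question.
\begin{quote}
Does \emph{every} system of algebraically independent equations become solvable
in polynomial time if the algorithm may give up a small fraction of the
equations?
\end{quote}
We show that it does, and we determine the price of making the fraction small.

To our knowledge, no subexponential algorithm was known for this problem, even
for quadratic equations. The closest worst-case results concern other tasks.
Deciding whether arbitrary polynomials can be made simultaneously small is the
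approximate polynomial satisfiability problem of Guo, Saxena and Sinhababu
\cite{GSS}. It is NP-hard and lies in the counting hierarchy \cite{BSTW}.
Independent systems are always positive instances, and we are concerned with
finding a witness. Aldi, Gharibian and Rudolph \cite{AGR} study the search
problem attached to the multihomogeneous B\'ezout theorem. For overdetermined
systems, Spencer \cite{Spencer} shows that computing a lexicographic Gr\"obner
basis remains NP-hard in a model where a constant fraction of the equations may
be ignored.

\subsection{Black-box input and cost}

Throughout, $d\ge2$ bounds the degrees. We write $\|f\|$ for the sum of the
moduli of the coefficients of a polynomial. For vectors, $\|x\|$ is the maximum
norm and $\|x\|_2$ the Hermitian norm.

Polynomials have coefficients in $\mathbb{Q}(i)$ and are given by programs that
evaluate them at points with coordinates in $\mathbb{Q}(i)$. An evaluation
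takes time polynomial in~$d$, in the bit length of the point, and in a size
parameter~$L$. We assume that $L$ also bounds the number of polynomials, the
bit length of a common denominator of their coefficients, and the bit length of
the rest of the input. This covers dense and sparse representations, branching
programs, and circuits of polynomially bounded formal degree. Derivatives are
obtained by interpolation.

\emph{Cost} means bit operations, and outputs are written in binary. Constants
in $O(\cdot)$ and $\poly(\cdot)$ are absolute, and we make no attempt to
optimize them.

\subsection{Main results I}

The basic result extends a partial solution to almost all the equations.

\begin{theorem}[Extension of partial solutions]\label{thm:main}
There is a randomized algorithm with the following property. Its input consists
of integers $b\ge1$ and $1\le k\le n$, a system $F=(f_1,\dots,f_n)$ of degree
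at most $d$ in $n$ variables, and a point $\xo$, such that
\[
 \|f_i\|\le 2^b,\qquad \|\xo\|\le 2^b,\qquad |\det DF(\xo)|\ge 2^{-b}.
\]
It returns a point $x$ at which the inequality $|f_i(x)|\le 2^{-b}$ fails for
fewer than $k$ indices~$i$, and for no index with $f_i(\xo)=0$. Its expected
cost is
\[
 d^{O(n/k)}\poly(n,b,L).
\]
\end{theorem}

The point $\xo$ need not be close to a zero. The same proof applies to
arbitrary complex coefficients in the BSS model. For $k=1$ all the equations
are solved, at the classical cost $d^{O(n)}$. Allowing $\sqrt n$ exceptions
brings the cost down to $d^{O(\sqrt n)}$, and for bounded~$d$ it is polynomial
with $n/\log n$ exceptions.

For integer polynomials a random $\xo$ will do, and no hypothesis remains.

\begin{theorem}[Approximation scheme]\label{thm:ptas}
Let $f_1,\dots,f_m\in\Z[i][x_1,\dots,x_n]$ have degree at most~$d$, norm at
most $2^b$ and transcendence degree $r\ge1$. Let $0<\varepsilon\le1$. With
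probability at least $\frac12$ and at cost $d^{O(1/\varepsilon)}\poly(n,b,L)$,
one can compute a point $x$ such that $|f_i(x)|\le2^{-b}$ for more than
$(1-\varepsilon)r$ indices~$i$.
\end{theorem}

The algorithm chooses which equations to give up. The guarantee on the others
is a backward error: $x$ solves them exactly once their constant terms are
changed by at most~$2^{-b}$. We do not claim that $x$ is near an exact zero, as
there may be none.

\begin{theorem}[Optimality]\label{thm:lower}
Consider the problem of Theorem~\ref{thm:ptas} with $m=r=n$.
\begin{enumerate}
\item[(i)] For every $d\ge2$ and every integer $1/\varepsilon$, there are
arbitrarily large instances, with $b=3$, on which every correct output has at
least $d^{1/\varepsilon-1}$ bits.
\item[(ii)] Let $d=3$ and assume that the system has a regular zero in
$\{0,1\}^n$. A randomized algorithm of cost $\poly(n,b,L,1/\varepsilon)$ would
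imply $\mathrm{NP}=\mathrm{RP}$. One of cost $2^{o(1/\varepsilon)}\poly(n,b,L)$
would solve \textup{3-SAT} on $v$ variables in randomized time $2^{o(v)}$.
\item[(iii)] For $d=3$ and some fixed $\varepsilon>0$, it is NP-hard to find a
correct \emph{real} output, even for real systems that have a real zero.
\end{enumerate}
\end{theorem}

\subsection{Main results II}

A \emph{linear structure} is a tuple $\Phi=(\varphi_1,\dots,\varphi_M)$ of
polynomials. The systems with this structure are those of the form
$A\Phi(x)=0$, where $A$ is a matrix with $m$ rows. They all vanish on the base
locus $\{\Phi=0\}$, and the problem is to find a zero elsewhere. If $\Phi$ has
transcendence degree~$r$ and $m<r$, the projective dimension theorem provides
points where the direction of $\Phi(x)$ is arbitrarily close to $\ker A$. Our
second main result finds such points, with no equation given up.

\begin{theorem}[Linear structures]\label{thm:linear}
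Let $\Phi\in\Z[i][x_1,\dots,x_n]^M$ have entries of degree at most~$d$ and norm
at most $2^b$, and transcendence degree~$r$. Let $A\in\Z[i]^{m\times M}$ with
$m<r$. With probability at least $\frac12$ and at cost
$d^{O(r/(r-m))}\poly(n,b,L)$, one can compute a point $x$ such that
\[
 \|\Phi(x)\|_2\ge2\quad\text{and}\quad \|A\Phi(x)\|_2\le2^{-b}\|\Phi(x)\|_2 .
\]
\end{theorem}

Thus $x$ lies outside the base locus and is an exact zero of a system $A'\Phi$
with the same structure, where $A'-A$ has operator norm at most $2^{-b}$. For
fixed $\varepsilon$ and $m\le(1-\varepsilon)r$, the cost is polynomial for
every structure and every~$A$.

Taking monomials for $\Phi$ gives sparse systems. Taking a parametrization of
the matrices or tensors of a given rank, we find a nonzero element of at most
that rank at an exponentially small angle from any prescribed subspace of
codimension at most $(1-\varepsilon)r$. Taking
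$\Phi=(f_1,\dots,f_m,x_1,\dots,x_n)$ gives homogeneous black-box systems as in
\cite{BCL}, with $m\le(1-\varepsilon)n$ and with no assumption of invariance or
conditioning.

\subsection{On the role of B\'ezout's inequality}

Numerical continuation keeps $n-1$ functions constant and moves along the
resulting curve. We choose these functions among both the $f_i$ and the
coordinates~$x_j$, and we move by Brownian motion. When the path starts to run
off to infinity, a coordinate tends to take the place of an equation in the
list of constant functions. We must show that this happens to few equations.

The walk preserves an explicit measure, in which each equation on the list has
weight~$\lambda$ and each coordinate has weight~$1$. By B\'ezout's inequality,
the states whose list contains $k$ or more coordinates have mass at most
$(8d)^n\lambda^{n-k}$. We can start the walk with density at most
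$100^n\lambda^{-n}$. Hence it is unlikely ever to be in such a state once
$\lambda^k$ is much larger than $(800d)^n$. This is the source of the exponent
$n/k$. The walk need not mix, and we never count or sample the zeros.

Several ingredients have known antecedents. Removing one constraint and adding
another imitates the basis exchange walk on a matroid \cite{ALOV}. Satisfying a
fraction of the constraints by Brownian motion recalls the partial coloring
algorithm of Lovett and Meka \cite{LM}. Guarantees for chains that do not mix
are studied in \cite{LMRRW}, and the use of Brownian motion in function theory
is surveyed in \cite{Davis}. Our path tracker combines the walk on spheres
\cite{Muller} with Poisson thinning \cite{LS}. As in \cite{Lairez20,BCL}, its
step length depends on higher derivatives.

\subsection{Organization of the paper}

Section~\ref{sec:walk} defines the walk in continuous time, and
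Section~\ref{sec:analysis} shows that it solves almost all the equations.
Section~\ref{sec:tracking} simulates it at polynomial cost and proves
Theorem~\ref{thm:main}. The other theorems are proved in
Section~\ref{sec:consequences}.

\section{Numerical continuation with exchanges}\label{sec:walk}

Until the end of Section~\ref{sec:tracking} we fix an input of
Theorem~\ref{thm:main}. We may assume that $F(\xo)\neq0$. Put
\begin{equation}\label{eq:lambda}
 \lambda=d^{\lceil150n/k\rceil}.
\end{equation}
The walk also depends on a small scale $\sigma>0$, fixed in
\S\ref{sec:ideal}, and on a parameter $\eta\in(0,1]$ that will decrease.

\subsection{Labels and states}

We use at most $3n$ \emph{labels}. Each label $c$ carries a polynomial $g_c$
and a weight $w_c$:
\[
\begin{array}{llll}
 \text{coordinate labels:} & g_c=x_j, & w_c=1 & (1\le j\le n);\\[2pt]
 \text{target labels:} & g_c=f_i/\sigma, & w_c=\lambda & (1\le i\le n);\\[2pt]
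 \text{source labels:} & g_c=(f_i-f_i(\xo))/\sigma,\quad & w_c=\eta\lambda\quad
   & (f_i(\xo)\ne0).
\end{array}
\]
The target labels with $f_i(\xo)=0$ are \emph{locked}. For a set $B$ of $n$
labels, let $G_B=(g_c)_{c\in B}$ and $J_B=\det DG_B$. A \emph{state} is a pair
$(B,x)$ such that $B$ contains all the locked labels and $J_B(x)\ne0$. We write
$\nc(B)$ and $\ns(B)$ for the numbers of coordinate labels and source labels
in~$B$. Every state has the same number $n'\ge1$ of unlocked labels.

Let $\omega$ be the probability measure on $\C$ with density
$p(y)=\pi^{-1}(1+|y|^2)^{-2}$. We define two measures on states:
\[
 \rho(B,\ud x)=|J_B(x)|^2\prod_{c\in B}p(g_c(x))\,\ud x,\qquad
 \mu_\eta(B,\ud x)=\Big(\prod_{c\in B}w_c\Big)\rho(B,\ud x).
\]
Note that
\begin{equation}\label{eq:weights}
 \mu_\eta=\eta^{\ns}\lambda^{n-\nc}\rho .
\end{equation}

\begin{lemma}\label{lem:bezout}
For each $B$, the image of $\rho(B,\cdot)$ under $G_B$ is at most
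$d^n\omega^{\otimes n}$. The total mass of $\rho$ is at most $(8d)^n$.
\end{lemma}

\begin{proof}
The real Jacobian of $G_B$ is $|J_B|^2$. So the density of the image at $y$,
relative to $\omega^{\otimes n}$, is the number of solutions of $G_B(x)=y$ with
$J_B(x)\ne0$. These solutions are isolated, so there are at most $d^n$ of them
by B\'ezout's inequality. There are at most $2^{3n}$ sets~$B$.
\end{proof}

\subsection{The exchange step}

Let $A$ be a set of $n-1$ labels and $y\in\C^A$. Let $C=C_{A,y}$ be the set of
points where $g_c=y_c$ for all $c\in A$ and where the differentials of these
$g_c$ are independent. It is a smooth algebraic curve. In a local holomorphic
coordinate on~$C$, with Laplacian $\Delta$, put
\begin{equation}\label{eq:kappa}
 \kappa_c=w_c\,\Delta\log(1+|g_c|^2)=\frac{4w_c|g_c'|^2}{(1+|g_c|^2)^2},
 \qquad \kappa=\sum_c\kappa_c ,
\end{equation}
the sum being over all labels. The coordinate labels make $\kappa$ positive.
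The ratios $\kappa_c/\kappa$ and the operator $\cD=\kappa^{-1}\Delta$ do not
depend on the local coordinate, and
\begin{equation}\label{eq:drift}
 \cD\log(1+|g_c|^2)=\frac1{w_c}\cdot\frac{\kappa_c}{\kappa}.
\end{equation}

Each component of $C$ is a compact Riemann surface with finitely many points
removed. Brownian motion on the compact surface avoids these points and is
recurrent. The diffusion with generator $\cD$ is a time change of it, and
therefore has infinite lifetime. Moreover, $\cD$ is the Laplace--Beltrami
operator of the conformal metric with area density~$\kappa$. So the transition
kernels of the diffusion are symmetric and preserve this area.

An \emph{exchange} transforms a state $(B,x)$ as follows.
\begin{enumerate}
\item Choose an unlocked label $a\in B$ uniformly, and put
$A=B\setminus\{a\}$.
\item On the curve $C_{A,y}$ through $x$, run the diffusion from $x$ for an
independent exponential time of mean~$1$. Let $x'$ be the endpoint.
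\item Choose a label $c$ with probability $(\kappa_c/\kappa)(x')$, and return
$(A\cup\{c\},x')$.
\end{enumerate}
The result is a state, because $\kappa_c(x')>0$ implies that $c\notin A$ and
$J_{A\cup\{c\}}(x')\ne0$.

Undoing the time change gives a second description of steps (2) and~(3). In any
local coordinate the point follows planar Brownian motion with
generator~$\Delta$. Each label $c$ has a clock that rings at rate $\kappa_c$,
and the first clock to ring stops the motion and supplies the new label.

\begin{lemma}\label{lem:invariance}
An exchange preserves $\mu_\eta$.
\end{lemma}

\begin{proof}
Fix $A$. Where the differentials of the $g_a$ with $a\in A$ are dependent, all
the $J_{A\cup\{c\}}$ vanish. Elsewhere we may complete $y=(g_a)_{a\in A}$ to
local coordinates $(y,\tau)$. In these coordinates,
\[
 \mu_\eta(A\cup\{c\},\ud x)
 =\frac1{4\pi}\Big(\prod_{a\in A}w_a\Big)\,
  \omega^{\otimes(n-1)}(\ud y)\;\kappa_c\,\ud\tau ,
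\]
where $\ud\tau$ is Lebesgue measure on $\C$. Step (1) turns $\mu_\eta$ into the
measure $\frac1{n'}\mu_\eta(A\cup\{c\},\ud x)$ on triples $(A,c,x)$, with $c$
the removed label. Given $A$ and $y$, the point $x$ is then distributed by the
area $\kappa\,\ud\tau$ on $C_{A,y}$. Given $x$ as well, $c$ has law
$\kappa_c/\kappa$. Steps (2) and (3) therefore preserve this measure on
triples. Finally, each $B$ arises from exactly $n'$ pairs $(A,c)$.
\end{proof}

\subsection{An idealized algorithm}\label{sec:ideal}

Let $B^\circ$ consist of the source labels and the locked labels, so that
$G_{B^\circ}=(F-F(\xo))/\sigma$. The walk starts at $(B^\circ,x)$, where
\begin{equation}\label{eq:start}
 x=\xo+\sigma\,DF(\xo)^{-1}u
\end{equation}
and $u$ is uniform in the unit polydisc. Taylor's formula gives
\[
 \|G_{B^\circ}(x)-u\|\le\sigma\,2^{\poly(n,d,b)},\qquad
 \Big|\frac{J_{B^\circ}(x)}{J_{B^\circ}(\xo)}-1\Big|
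 \le\sigma\,2^{\poly(n,d,b)} .
\]
Put $\ell=\lceil\log_2(40n)\rceil$ and $W=(100\cdot2^\ell)^n$. We choose for
$\sigma$ a power of $\frac12$, with $\log\frac1\sigma\le\poly(n,d,b)$, so small
that both errors above are at most $\frac12$ and that
\begin{equation}\label{eq:sigma}
 nW(8d)^n\,(2^{b+1}\sigma)^2\le\tfrac1{100}.
\end{equation}

On its support, $x$ has density $\pi^{-n}|J_{B^\circ}(\xo)|^2$. There the
density of $\rho(B^\circ,\cdot)$ is at least
$\frac14(25\pi)^{-n}|J_{B^\circ}(\xo)|^2$. Since $\nc(B^\circ)=0$, the law
$\nu^\circ$ of the initial state satisfies
\begin{equation}\label{eq:warm}
 \nu^\circ\le100^n\lambda^{-n}\mu_1 .
\end{equation}

Finally, put $\Psi=2n\log(1+\|F(\xo)\|/\sigma)$, and fix an integer
$T\le\poly(n,d,b,\lambda)$ with
\begin{equation}\label{eq:T}
 T\ge2^\ell n+2\lambda\Psi .
\end{equation}
Algorithm~\ref{algo:walk} performs at most $N=(\ell+1)T$ exchanges.

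\begin{algo}
\begin{description}
\item[Input] $F$, $\xo$, $b$ and $k$ as in Theorem~\ref{thm:main}.
\item[Output] A point $x\in\C^n$.
\item[Postcondition] See Proposition~\ref{prop:correct}.
\end{description}
\begin{algorithmic}
\Function{Walk}{$F$, $\xo$, $b$, $k$}
\State $B\gets B^\circ$; draw $x$ by \eqref{eq:start}
\For{$j$ from $0$ to $\ell$} \Comment{stage $j$}
  \State $\eta\gets2^{-j}$; draw $t$ uniformly in $\{0,\dots,T-1\}$
  \State apply $t$ exchanges to $(B,x)$
\EndFor
\State \Return $x$
\EndFunction
\end{algorithmic}
\caption{The exchange walk, with exact Brownian motion}\label{algo:walk}
\end{algo}

\section{Probabilistic analysis of the walk}\label{sec:analysis}

We prove two statements about Algorithm~\ref{algo:walk}. The first says that it
is correct. The second bounds the numbers that it meets. For $P>0$, put
\[
 \Omega_B(P)=\big\{x\in\C^n :\ |J_B(x)|\ge2^{-P},\ \
 |g_c(x)|\le2^P\text{ for all labels }c\big\}.
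\]

\begin{proposition}[Correctness]\label{prop:correct}
With probability at least $0.84$, the inequality $|f_i(x)|\le2^{-b-1}$ fails at
the output for fewer than $k$ indices, and for no index with $f_i(\xo)=0$.
\end{proposition}

\begin{proposition}[Size of the numbers]\label{prop:range}
For a suitable $P\le\poly(n,d,b,\lambda)$, the following holds with probability
at least $0.97$. In every exchange, the whole path lies in $\Omega_B(P-1)$,
where $B$ is the set of labels at the beginning of that exchange.
\end{proposition}

\subsection{The source labels disappear}

On each curve, $f_i$ moves as a time-changed Brownian motion on the Riemann
sphere. In the long run, its source and target clocks therefore ring in the
ratio $\eta:1$, whatever the rest of the walk does.

\begin{lemma}\label{lem:sources}
At the end of the stage with parameter $\eta$, we have $\E[\ns]\le2\eta n$.
\end{lemma}

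\begin{proof}
Consider the function
\[
 \psi=\sum_{i\,:\,f_i(\xo)\ne0}
 \log\frac{1+|f_i-f_i(\xo)|^2/\sigma^2}{1+|f_i|^2/\sigma^2}.
\]
The inequality $1+|y|^2\le(1+|z|^2)(1+|y-z|)^2$ shows that $|\psi|\le\Psi$
on~$\C^n$. By \eqref{eq:drift}, $\cD\psi$ is bounded too. Dynkin's formula at an
exponential time of mean~$1$ gives $\E[\psi(x')-\psi(x)]=\E[\cD\psi(x')]$ for
each exchange. By \eqref{eq:drift} again, the right-hand side equals
\[
 \frac1{\eta\lambda}\Prob[\text{the new label is a source}]
 -\frac1\lambda\Prob[\text{the new label is a target}].
\]

Suppose that the stage is run for $T$ exchanges, numbered from~$0$. Let $p_t$
be the probability that exchange $t$ adds a source label. Summing over $t$
gives
\[
 \sum_{t<T}p_t\le\eta T+2\eta\lambda\Psi .
\]
Let $S_t$ be the expectation of $\ns$ after $t$ exchanges. The removed label is
uniform among $n'$ labels, so $S_{t+1}=S_t-S_t/n'+p_t$. Hence
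\[
 \frac1{n'}\sum_{t<T}S_t=S_0-S_T+\sum_{t<T}p_t
 \le n+\eta T+2\eta\lambda\Psi\le2\eta T,
\]
by \eqref{eq:T}. The expectation to be bounded is $\frac1T\sum_{t<T}S_t$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:correct}}

For a probability measure $\nu$ and a finite measure~$\mu$, let
$\Ent(\nu\,|\,\mu)=\int\log\frac{\ud\nu}{\ud\mu}\,\ud\nu$. We use two standard
consequences of Jensen's inequality. This quantity is at least minus the
logarithm of the mass of~$\mu$. It does not increase when we apply to $\nu$ a
Markov kernel that preserves~$\mu$.

We follow $\Ent(\nu\,|\,\mu_\eta)$, where $\nu$ is the law of the state and
$\eta$ is the current parameter. Initially it is at most
$n\log100-n\log\lambda$, by \eqref{eq:warm}. A stage does not increase it, by
Lemma~\ref{lem:invariance}. Halving $\eta$ increases it by $\E[\ns]\log2$, by
\eqref{eq:weights}, and this is at most $2\eta n\log2$ by
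Lemma~\ref{lem:sources}. These increases add up to at most $n\log16$. So at the
end,
\[
 \Ent(\nu\,|\,\mu_\eta)\le n\log1600-n\log\lambda .
\]
On the other hand, \eqref{eq:weights} and Lemma~\ref{lem:bezout} give
\[
 \Ent(\nu\,|\,\mu_\eta)\ge\Ent(\nu\,|\,\rho)-(n-\E[\nc])\log\lambda
 \ge-n\log(8d)-(n-\E[\nc])\log\lambda .
\]
Since $12800\,d\le d^{15}$, comparing the two bounds and using
\eqref{eq:lambda} yields
\[
 \E[\nc]\le\frac{n\log(12800\,d)}{\log\lambda}\le\frac k{10}.
\]
Thus $\Prob[\nc\ge k]\le\frac1{10}$ for the final state. By
Lemma~\ref{lem:sources}, we also have
$\Prob[\ns\ge1]\le2^{1-\ell}n\le\frac1{20}$.

It remains to bound the values of the target labels. An exchange preserves any
inequality of the form $\nu\le C\mu_\eta$. Moreover
$\mu_\eta\le2^n\mu_{\eta/2}$ and $\mu_\eta\le\lambda^n\rho$. So \eqref{eq:warm}
implies that
\begin{equation}\label{eq:sup}
 \nu\le W\rho
\end{equation}
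before and after every exchange, conditionally on the lengths of the stages. We
have $\omega\{|y|>s\}\le s^{-2}$. By Lemma~\ref{lem:bezout}, \eqref{eq:sup} and
\eqref{eq:sigma}, the probability that the final state has
$|g_c(x)|>2^{-b-1}/\sigma$ for some $c\in B$ is at most $\frac1{100}$.

Outside these three events, $B$ contains more than $n-k$ target labels,
including the locked ones, and $|f_i(x)|\le2^{-b-1}$ for each of them.\qed

\subsection{Proof of Proposition~\ref{prop:range}}

We condition on the lengths of the stages and exclude three events, each of
probability at most $\frac1{100}$.

Let $V=\sum_j\log(1+|x_j|^2)$. At the initial point, $V$ is at most some
$V_0\le\poly(n,d,b)$. By \eqref{eq:drift}, $\cD V\le1$ on every curve. The
expected total duration of the diffusions is at most~$N$. Since $V\ge0$,
optional stopping shows that $V$ reaches $P_1=100(V_0+N)$ with probability at
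most $\frac1{100}$. Call a point \emph{moderate} if $V\le P_1$ there. At
moderate points, all the $|g_c|$ and $|J_B|$ are at most $2^{P_2}$, for some
$P_2\le\poly(n,d,b,\lambda)$.

Next, the moderate points lie in a polydisc of volume $(\pi e^{P_1})^n$, and
$p\le1/\pi$. So the states with $x$ moderate and $|J_B(x)|\le2^{-P_3}$ have
$\rho$-mass at most $8^ne^{nP_1}2^{-2P_3}$. By \eqref{eq:sup}, we can choose
$P_3\le\poly(n,d,b,\lambda)$ so that, with probability at least $0.99$, no
exchange begins in such a state.

Finally, consider an exchange that begins at a moderate point with
$|J_B|>2^{-P_3}$. On the curve, $\log_2|J_B|$ is harmonic away from the zeros
of~$J_B$. Stop the diffusion when $V$ reaches $P_1$ or when $\log_2|J_B|$
reaches $1-P$. Then $\log_2|J_B|$ is a martingale with values in $[1-P,P_2]$
that starts above $-P_3$. It reaches $1-P$ with probability at most
$(P_2+P_3)/(P_2+P-1)$. With $P=100N(P_2+P_3)+1$, this happens in some exchange
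with probability at most $\frac1{100}$.\qed

\section{Tracking a Brownian path}\label{sec:tracking}

Proposition~\ref{prop:range} allows condition numbers exponential in~$P$, and
the curves may have exponential degree. We show that an exchange can still be
simulated in $\poly(P)$ steps. After increasing~$P$, we may assume that it
exceeds $n$, $d$, $b$, $\lambda$, $N$ and all the $\log_2\|g_c\|$.

Fix the set $B$ and the removed label $a$. Write $G=G_B$, $J=J_B$ and
$\Omega=\Omega_B$.

\subsection{The step length}

On $\{J\ne0\}$, consider the holomorphic vector field
$\xi=2^{P+2}\,DG^{-1}e_a$, where $e_a$ is the basis vector indexed by~$a$. Its
local flow $X_x(\tau)$ satisfies
\begin{equation}\label{eq:flow}
 X_x(0)=x,\qquad G(X_x(\tau))=G(x)+2^{P+2}\tau e_a .
\end{equation}
So $\tau$ is a local coordinate on the curve of the exchange.

Let $\cH$ consist of $1/J$ and all the $g_c$. For $h\in\cH$, put
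$h_j=\xi^jh/j!$, so that $h(X_x(\tau))=\sum_jh_j(x)\tau^j$. By Cramer's rule and
induction on~$j$, $h_j$ is a polynomial in $x$ and $1/J$ of degree $\poly(P,j)$
and norm $2^{\poly(P,j)}$. Hence
\begin{equation}\label{eq:hj}
 |h_j|+\|Dh_j\|\le2^{\poly(P,j)}\quad\text{on }\Omega(P+1).
\end{equation}
For an order $K\ge1$ to be chosen, define
\[
 A_j^h=\big(1+|h_0|^2+\dots+|h_j|^2\big)^{1/2},\qquad
 \gamma(x)=\max_{h\in\cH,\ 0\le j<K}\frac{A_{j+1}^h(x)}{A_j^h(x)} .
\]
Taking $h=g_a$ and $j=0$ shows that $\gamma\ge2$ on $\Omega(P)$.

\begin{lemma}\label{lem:disc}
For a suitable $K\le\poly(P)$ and every $x\in\Omega(P)$, the flow $X_x$ is
defined on the disc $|\tau|<1/(4\gamma(x))$. On this disc,
\begin{equation}\label{eq:variation}
 |h(X_x(\tau))-h(x)|\le\tfrac12A_0^h(x)\qquad\text{for all }h\in\cH .
\end{equation}
In particular, $X_x(\tau)\in\Omega(P+1)$.
\end{lemma}

\begin{proof}
Let $\hat h(\tau)=\sum_{j\le K}h_j(x)\tau^j$. We have
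$|h_j(x)|\le\gamma^jA_0^h$ for $j\le K$. Therefore
\[
 |\hat h(\tau)|\le2A_0^h\le2^{P+2}\ \text{ if }|\tau|\le\tfrac1{2\gamma},\qquad
 |\hat h(\tau)-h(x)|\le\tfrac13A_0^h\ \text{ if }|\tau|\le\tfrac1{4\gamma}.
\]
Let $Y(\tau)$ be the vector of the $\hat h$ for the coordinate labels, and let
$v(\tau)$ be $\hat h$ for $h=1/J$. The polynomials $g_c(Y)-\hat g_c$ and
$vJ(Y)-1$ vanish to order $K+1$ at $\tau=0$. On the larger disc they are
bounded by $2^Q$, where $Q\le\poly(P)$ does not depend on~$K$. By the Schwarz
lemma, they are at most $2^{Q-K}$ on the smaller disc.

Let $\tau$ lie in the smaller disc and let $K>Q$. Then $|J(Y)|\ge2^{-P-3}$. So
there is $\Theta\le2^{\poly(P)}$, independent of~$K$, that bounds
$\|DG(Y)^{-1}\|$ as well as the first two derivatives of $J$ and of the $g_c$ on
the unit ball around~$Y$. By \eqref{eq:flow},
$(\hat g_c)_{c\in B}=G(x)+2^{P+2}\tau e_a$. Hence the map
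\[
 z\longmapsto z-DG(Y)^{-1}\big(G(z)-G(x)-2^{P+2}\tau e_a\big)
\]
moves $Y$ by at most $\Theta2^{Q-K}$. On the ball of radius $2^{-K/2}$
around~$Y$, its Lipschitz constant is at most $\Theta^22^{-K/2}$.

If $K$ is a large enough polynomial in~$P$, this map is a contraction of the
ball into itself. Its fixed point $Z(\tau)$ is holomorphic in~$\tau$, being a
uniform limit of iterates. It satisfies \eqref{eq:flow} and $J(Z)\ne0$, so
$Z=X_x$. For each $h\in\cH$ we obtain
$|h(Z)-\hat h|\le2^{\poly(P)-K/2}\le\frac16$, and \eqref{eq:variation} follows.
\end{proof}

We fix this $K$ and define the step length
\[
 \delta(x)=\frac1{32\,n\lambda\,\gamma(x)} .
\]
We use $\zeta=\tau/\delta(x)$ as a coordinate on the curve, for $|\zeta|\le1$.
On this disc, \eqref{eq:variation} and Cauchy's estimate give
$|\ud h/\ud\tau|\le4\gamma A_0^h(x)$ and $1+|h|^2\ge\frac14A_0^h(x)^2$. So the
rates \eqref{eq:kappa} in the coordinate $\zeta$ satisfy
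\begin{equation}\label{eq:rates}
 \kappa_c\le256\,\lambda\,\delta^2\gamma^2=\frac1{4n^2\lambda},
 \qquad\text{and thus}\qquad\kappa\le1 .
\end{equation}

\subsection{Disc steps}

Let $q(\zeta)=4/(1+|\zeta|^2)$. Run planar Brownian motion with generator
$\Delta$ from~$0$ until it reaches the unit circle or a clock of rate $q$
rings. Let $\chi$ be the law of its final position. This law is invariant under
rotations and does not depend on the input.

It is also explicit. The function $1+|\zeta|^2$ is annihilated by $\Delta-q$.
So the Green function of this operator on the disc, with pole at~$0$, equals
$\frac1{2\pi}(1+s^2)I(s)$ at radius~$s$, where
$I(s)=\int_s^1t^{-1}(1+t^2)^{-2}\,\ud t$. Integrating $q$ against it gives
\begin{equation}\label{eq:chi}
 \chi\{|\zeta|>s\}=\frac1{1+s^2}-2s^2I(s)\qquad(0<s<1).
\end{equation}
In particular, the unit circle has probability $\frac12$.

By \eqref{eq:rates} we have $\kappa\le q$, so the clocks of the labels can be
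obtained by thinning the clock of rate~$q$. A ring at $\zeta$ is assigned to the
label $c$ with probability $\kappa_c(\zeta)/q(\zeta)$, and is ignored with the
remaining probability. This gives Algorithm~\ref{algo:track}, whose iterations
we call \emph{disc steps}. By the strong Markov property, the successive values
of $x$ can be realized as points on the path of the exchange. If the algorithm
returns a state, it is then the result of that exchange.

\begin{algo}
\begin{description}
\item[Input] A state $(B,x)$ and an unlocked label $a\in B$.
\item[Output] A state or \textsc{Fail}.
\item[Postcondition] A returned state is the result of the exchange that
removes~$a$.
\end{description}
\begin{algorithmic}
\Function{Track}{$B$, $x$, $a$}
\While{$x\in\Omega_B(P)$}
  \State draw $\zeta$ from $\chi$; $x'\gets X_x(\delta(x)\zeta)$
  \If{$|\zeta|<1$}
    \State select at most one label, $c$ having probability
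      $\kappa_c(\zeta)/q(\zeta)$
    \State \textbf{if} $c$ is selected \textbf{then return}
      $((B\setminus\{a\})\cup\{c\},\,x')$
  \EndIf
  \State $x\gets x'$
\EndWhile
\State \Return \textsc{Fail}
\EndFunction
\end{algorithmic}
\caption{Simulation of one exchange}\label{algo:track}
\end{algo}

\subsection{The number of steps}

\begin{proposition}\label{prop:steps}
On every input, Algorithm~\ref{algo:track} performs at most $\poly(P)$ disc
steps on average.
\end{proposition}

The derivative that limits the length of a step will also make a bounded
potential increase. This rests on the following form of complex uniform
convexity; compare \cite{DGT}.

\begin{lemma}\label{lem:convex}
Let $v$ be a vector-valued holomorphic function without zeros near the closed
unit disc. Let $\alpha,\theta\in(0,1]$. If
$\|v'(0)\|_2\ge\theta\|v(0)\|_2$, then
\[
 \frac1{2\pi}\int_0^{2\pi}\|v(e^{it})\|_2^\alpha\,\ud t
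 \ge\Big(1+\frac{\alpha^2\theta^2}{16}\Big)\|v(0)\|_2^\alpha .
\]
\end{lemma}

\begin{proof}
Let $\phi$ be holomorphic in the disc, with real part $\log\|v\|_2$ on the
circle. Then $u=e^{-\phi}v$ has norm~$1$ on the circle. Put $s=\|u(0)\|_2$ and
$\beta=|\phi'(0)|$. Parseval's identity gives $s^2+\|u'(0)\|_2^2\le1$, so
\[
 \theta\le\frac{\|v'(0)\|_2}{\|v(0)\|_2}\le\beta+\sqrt{s^{-2}-1}.
\]
Parseval's identity for $e^{\alpha\phi/2}$ shows that the mean in the statement
is at least
\[
 |e^{\phi(0)}|^\alpha\Big(1+\frac{\alpha^2\beta^2}4\Big)
 =\|v(0)\|_2^\alpha\,s^{-\alpha}\Big(1+\frac{\alpha^2\beta^2}4\Big).
\]
If $\beta\ge\theta/2$, we are done, since $s\le1$. Otherwise
$s^{-2}\ge1+\theta^2/4$, and then
$s^{-\alpha}\ge1+\frac\alpha2\log(1+\theta^2/4)\ge1+\alpha\theta^2/16$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steps}]
By \eqref{eq:hj}, there is $\alpha\in(0,1]$ with $1/\alpha\le\poly(P)$ such that
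$(A_j^h)^\alpha\le2$ on $\Omega(P+1)$, for all $h\in\cH$ and $j<K$. Put
\[
 U=\sum_{h\in\cH}\ \sum_{j<K}(A_j^h)^\alpha .
\]
Every disc step ends in $\Omega(P+1)$, where $0\le U\le2(3n+1)K$.

Consider a step from $x\in\Omega(P)$. As a function of~$\zeta$, each term of $U$
is $\|v\|_2^\alpha$ for the holomorphic map
\[
 v(\zeta)=(1,h_0,\dots,h_j)\big(X_x(\delta(x)\zeta)\big).
\]
It is therefore subharmonic, and its mean over any circle centered at~$0$ is at
least its value at~$0$. Now take the pair $(h,j)$ that realizes $\gamma(x)$.
Since $\xi h_j=(j+1)h_{j+1}$ and $\gamma\ge2$,
\[
 \|v'(0)\|_2\ge\delta\,|h_{j+1}(x)|=\delta\sqrt{\gamma^2-1}\,A_j^h(x)
 \ge\theta\,\|v(0)\|_2,\qquad\text{where }\theta=\frac1{64n\lambda}.
\]
The law $\chi$ is invariant under rotations and gives probability $\frac12$ to
the unit circle, and $\|v(0)\|_2\ge1$. By Lemma~\ref{lem:convex}, each step
thus increases $U$ by at least $\alpha^2\theta^2/32$ in conditional
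expectation. So the expected number of steps is at most
$64(3n+1)K/(\alpha\theta)^2$.
\end{proof}

\subsection{Finite precision and proof of Theorem~\ref{thm:main}}

Run Algorithm~\ref{algo:walk}, using Algorithm~\ref{algo:track} for the
exchanges. By Proposition~\ref{prop:steps} and Markov's inequality, there is
$R\le\poly(P)$ such that more than $R$ disc steps occur in all with probability
at most $\frac1{100}$. Call the run \emph{good} if it takes at most $R$ steps
and the conclusions of Propositions~\ref{prop:correct} and~\ref{prop:range}
hold. This has probability at least $0.8$. It remains to reproduce a good run
with rational numbers.

\smallskip\noindent\emph{Cost of a step.}
Let $x\in\Omega(P)$ be rational. The Taylor coefficients of $X_x$ are computed
one at a time from \eqref{eq:flow}. Each requires a linear solve with the matrix
$DG(x)$, and the composition of $G$ with a polynomial curve, which we obtain by
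evaluation and interpolation. The $h_j(x)$ are obtained in the same way. These
numbers have polynomial bit length, since they are values at $(x,1/J(x))$ of
polynomials of polynomial degree and coefficient length.

By Lemma~\ref{lem:disc} and Cauchy's estimate, $O(P+p)$ terms give
$X_x(\delta\zeta)$ within $2^{-p}$. The law $\chi$ is sampled by inverting
\eqref{eq:chi} through bisection. So we can carry out a disc step and round its
result to within $2^{-p}$ at cost $\poly(P,p,L)$. Each random choice can be
made to agree with the exact one, up to an error $2^{-p}$ in~$\zeta$, except
with probability $2^{-p}$.

\smallskip\noindent\emph{Propagation of errors.}
By \eqref{eq:hj}, and because all the $A_j^h$ are at least~$1$, the function
$\delta$ is Lipschitz along segments in $\Omega(P)$ with constant
$2^{\poly(P)}$. The point $X_x(\delta(x)\zeta)$ depends continuously on
$(x,\zeta)$. It solves \eqref{eq:flow} and stays in $\Omega(P+1)$, where
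$\|DG^{-1}\|\le2^{\poly(P)}$. So it obeys a Lipschitz bound of the same form.
By \eqref{eq:kappa} and \eqref{eq:hj}, so do the probabilities $\kappa_c/q$.
Let $2^Q$, with $Q\le\poly(P)$, be a common Lipschitz constant. After increasing
$Q$, every point within $2^{-Q}$ of $\Omega(P-1)$ lies in $\Omega(P)$.

Couple the rounded run with the exact run, and suppose that the latter is good.
As long as their discrete choices agree and the error is below $2^{-Q}$, a step
turns an error $e$ into at most $2^Q(e+2^{-p})+2^{-p}$. Take $p$ to be a large
enough polynomial in~$P$. Then the error stays below $2^{(Q+2)R-p}$, which is as
small as we wish on the scale $2^{-\poly(P)}$. In particular, the probability
that some discrete choice differs is at most $\frac1{20}$. If none differs, the
final values of each $f_i$ in the two runs are within $2^{-b-1}$ of each other.

\smallskip\noindent\emph{Conclusion.}
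We stop the rounded run if it fails or exceeds $R$ steps. It costs
$\poly(P,L)=d^{O(n/k)}\poly(n,b,L)$, and with probability at least $\frac34$ it
returns a point as required. We test the output by evaluating~$F$, and start
again if the test fails.\qed

\section{Consequences and lower bounds}\label{sec:consequences}

\subsection{Proof of Theorem~\ref{thm:ptas}}

In characteristic zero, $r$ is the generic rank of the Jacobian matrix. Draw
$\xo$ uniformly in $\{1,\dots,4nd\}^n$. By the Schwartz--Zippel lemma, the rank
at $\xo$ is $r$ with probability at least $\frac34$. In that case, select a
nonsingular $r\times r$ submatrix. Keep the corresponding polynomials, and fix
the other variables at their values in~$\xo$.

We obtain a square system whose Jacobian determinant at $\xo$ is a nonzero
Gaussian integer. Its polynomials have norm at most $2^b(4nd)^d$. Apply
Theorem~\ref{thm:main} with $b+\lceil d\log_2(4nd)\rceil$ in place of $b$, and
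with $k=\lceil\varepsilon r\rceil$. At most $k-1<\varepsilon r$ of these $r$
equations fail, and $r/k\le1/\varepsilon$. With probability at least $\frac34$,
the cost is at most four times its expectation.\qed

\subsection{Proof of Theorem~\ref{thm:linear}}

We keep $A\Phi$ almost constant while making $\Phi$ large. For this it suffices
to solve any one of $r-m$ auxiliary equations.

Choose $\xo$ as above and fix all but $r$ variables. With probability at least
$\frac34$, we find a matrix $S$ that selects $r$ entries of $\Phi$ and for which
$S\,D\Phi(\xo)$ is invertible. Let $\tilde A$ be $A$ with $r-m$ zero rows
appended. Then $\det\big((\tilde A+tS)D\Phi(\xo)\big)$ is a polynomial in $t$ of
degree exactly~$r$. So it is nonzero at one of the values $t=2^{-b-1}/j$ with
$1\le j\le r+1$. Fix such a $t$, and put $H=(\tilde A+tS)\Phi$. Choose an
integer $Y$ of polynomial bit length with
$Y-1\ge2^{b+1}(\|H(\xo)\|_2+r)$, and define
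\[
 f_i=H_i-H_i(\xo)\quad(i\le m),\qquad f_i=H_i-Y\quad(m<i\le r).
\]

The hypotheses of Theorem~\ref{thm:main} hold with $b$ replaced by some
$b'\le\poly(n,d,b,L)$. Apply it with $k=r-m$. The output satisfies
$|f_i(x)|\le1$ for all $i\le m$, and for at least one $i>m$. The latter
inequality gives $\|\Phi(x)\|_2\ge Y-1\ge2$. The former give
\[
 \|A\Phi(x)\|_2\le\|H(\xo)\|_2+r+t\,\|\Phi(x)\|_2\le2^{-b}\|\Phi(x)\|_2 .
\]
The bound on the cost follows as before.\qed

\subsection{Proof of Theorem~\ref{thm:lower}}

All the systems below have triangular Jacobian matrices with nonzero diagonal
entries, so they are algebraically independent.

(i) Take $k$ disjoint copies of \eqref{eq:chain}, each with $m=1/\varepsilon$
equations. Then $\varepsilon n=k$, so a correct output solves every equation of
some copy within~$1$. In that copy $|z_1|\ge3$, and by induction
\begin{equation}\label{eq:growth}
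 |z_{j+1}|-1\ge|z_j|^d-2\ge(|z_j|-1)^d .
\end{equation}
Hence $|z_m|\ge2^{d^{m-1}}$.

(ii) Take a 3-CNF formula with $v$ variables and $s$ clauses. For a clause $C$,
let $w_C(u)$ be the product of three factors $u_i$ or $1-u_i$ that equals $1$ on
the assignments violating $C$ and $0$ on the others. Suppose that
$|u_i^2-u_i|\le e\le\frac1{100}$ for the variables of~$C$. Then each of them is
within $2e$ of a bit $u_i^*$, and
\begin{equation}\label{eq:round}
 |w_C(u)-w_C(u^*)|\le(1+2e)^3-1\le7e .
\end{equation}
Put $\varepsilon=1/(2v)$, and take one or more disjoint copies of the $2v$
equations
\[
 u_i^2=u_i\quad(i\le v),\qquad z_1=5\sum_Cw_C(u),\qquad
 z_{j+1}=z_j^2\quad(j<v).
\]
A satisfying assignment gives a regular zero with $z=0$. If
$2^{-b}\le1/(100s)$, a correct output solves a whole copy within $1/(100s)$. If
the assignment $u^*$ of that copy violates a clause, then $|z_1|\ge3$ by
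\eqref{eq:round}, and the output has at least $2^{v-1}$ bits by
\eqref{eq:growth}. So a correct output produced in less time than this yields a
satisfying assignment. Both claims follow.

(iii) We use the following form of the PCP theorem \cite{Feige}. For some
$\varepsilon_0>0$, among 3-CNF formulas in which each variable occurs in exactly
five clauses, it is NP-hard to distinguish the satisfiable ones from those where
every assignment violates at least a fraction $\varepsilon_0$ of the clauses.
For such a formula, consider the $n=v+s\le2s$ equations
\[
 u_i^2=u_i,\qquad z_C^2=1-2w_C(u).
\]
They have a real zero if the formula is satisfiable. Suppose that a real point
solves, within $\frac1{100}$, the equation of a clause and those of its three
variables. By \eqref{eq:round} and $z_C^2\ge0$, the rounded assignment satisfies
that clause. So rounding a correct real output violates at most
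$5\varepsilon n\le10\varepsilon s$ clauses. It suffices to take
$\varepsilon<\varepsilon_0/10$.\qed

\end{document}
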